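\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\uu}{\mathfrak{u}}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Instanton Torsion Order and Connected Sums]{Instanton Torsion Order, Unknotting Number, and Connected Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $K$ is a torus knot, or any other algebraic knot, then $u(K\#J)\ge u(K)/8$ for every knot $J$. For $K=T_{2,n}$ the bound improves to $n/6$. Thus the unknotting number of the ribbon knot $T_{2,n}\#-T_{2,n}$ grows linearly in $n$, although its Lee and knot Floer torsion orders are both $1$. The bounds come from a torsion order in the instanton complex of an orbifold with small cone angle.
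\end{abstract}

\maketitle

\section{Introduction}

In \cite{AD}, Alishahi and Dowlin used Lee's deformation of Khovanov homology to bound the unknotting number $u(K)$ from below. Their bound $\uu_X(K)$ is the largest order of $X$-torsion in Lee homology, and it has close relatives in Bar-Natan homology \cite{Ali} and knot Floer homology \cite{AE}. A torsion order, unlike the signature or Rasmussen's invariant, cannot be cancelled by adding a summand to the knot. This makes it a natural tool for the following old problem.

\begin{question}\label{q:main}
How small can $u(K\#J)$ be in terms of $u(K)$? Is it always at least $u(K)$?
\end{question}

Additivity of the unknotting number would settle this, but Brittenham and Hermiller showed that additivity fails, already for $T_{2,7}\#-T_{2,7}$ \cite{BH1}. More counterexamples appear in \cite{BH2,DKT}. Lower bounds are scarce. Scharlemann proved that composite knots have $u\ge2$ \cite{Sch}, and the number of generators of the Alexander module gives a bound that goes back to Wendt \cite{Wendt}. For $p<q$, Alishahi and Eftekhary \cite{AE} obtained $u(T_{p,q}\#J)\ge p-1$, whereas $u(T_{p,q})=(p-1)(q-1)/2$ by \cite{KM93}. The knot Floer torsion order cannot close this gap, because it is less than the bridge number \cite{JMZ}.

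The basic test case is $T_{2,n}\#-T_{2,n}$. This knot is slice, so concordance invariants say nothing about it. It is alternating, so its Lee and knot Floer torsion orders are $1$. Its Alexander module has two generators. To our knowledge, it has not been known whether the unknotting numbers of these knots are bounded.

In this paper we answer the first part of Question \ref{q:main}, up to a universal constant, whenever $K$ is an algebraic knot.

\begin{thm}\label{thm:main}
Let $K$ be an algebraic knot or the mirror of one, and let $J$ be any knot. Then
\[ u(K\#J)\ge \frac{u(K)}{8}. \]
For nontrivial torus knots we have $u(T_{p,q}\#J)\ge pq/16$ and $u(T_{2,n}\#J)\ge n/6$.
\end{thm}

\begin{cor}\label{cor:ribbon}
For odd $n\ge3$, we have $n/6\le u(T_{2,n}\#-T_{2,n})\le n-1$. If each of $K$ and $K'$ is an algebraic knot or the mirror of one, then $u(K\#K')\ge (u(K)+u(K'))/16$.
\end{cor}

\begin{cor}\label{cor:twist}
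Let $K_m$ be obtained from a knot $K_0$ by $m$ full twists along an unknotted circle which has linking number $\ell\ge2$ with $K_0$. There is a constant $d$ such that $u(K_m\#J)\ge \ell^2|m|/16-d$ for all $m$ and all knots $J$.
\end{cor}

The constants are not optimized, and the second part of Question \ref{q:main} remains open.

We follow the plan of \cite{AD}, with a different complex. For each odd $\nu\ge5$, we tie $K$ into an orbifold $Y_K$ along an edge of cone angle $2\pi/\nu$. We then form an instanton complex in which the exponent of a variable $X$ records energy. Its torsion order, suitably scaled, is a number $\uu_\nu(K)$.

\begin{thm}\label{thm:bound}
For all knots $K$ and $J$ and all odd $\nu\ge5$, we have $\uu_\nu(K)\le u(K\#J)$.
\end{thm}

The strength of this bound comes from a difference of scales. The holonomy of a flat connection around a crossing circle is a rotation by at most $4\pi/\nu$. As a result, a crossing change can be imitated by a perturbation of size $1/\nu^2$, and the crossing change maps compose to essentially $X^{1/\nu^2}$. On the other hand, when $\nu$ is comparable to $pq$, the flat connections for $T_{p,q}$ are separated by energies of order $1/\nu$. Roughly $\nu$ crossing changes are therefore needed to cancel them. The whole argument takes place below the energy at which bubbles can form.

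Several ingredients are due to others. Imitating a surgery by a holonomy perturbation is Floer's idea \cite{BD}, see also \cite{KM04}. The dependence of energy on the holonomy around a knot goes back to Kronheimer and Mrowka \cite{KM93}, and Floer theories with varying holonomy were studied by Echeverria \cite{Ech} and Imori \cite{Imo}. The closest earlier work is that of Daemi and Scaduto \cite{DS}, who used the Chern--Simons filtration at cone angle $\pi$ to bound the clasp number, and hence the unknotting number. Those bounds are concordance invariants, so they vanish on $K\#-K$. Our torsion order is modelled instead on Chekanov's displacement argument \cite{Che} and on Usher's boundary depth \cite{Ush}.

\section{Background}

In this section we set up the algebra, the orbifold, and the instanton complex. Complexes have coefficients in $\F=\Z/2$ and are ungraded.

\subsection{Truncated Complexes}

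Let $\Lambda$ be the ring of formal sums $\sum_i X^{r_i}$ over $\F$, where the real exponents $0\le r_1<r_2<\cdots$ are finite in number or tend to infinity. This is a valuation ring, and we write $\mathfrak m$ for its maximal ideal.

For $E>0$, an \emph{$E$-complex} is a finitely generated free $\Lambda$-module $C$ with an endomorphism $\partial$ such that $\partial^2\equiv0 \bmod X^E$. Chain maps, and the relation $\simeq$ of chain homotopy, are also defined modulo $X^E$. A tensor product of $E$-complexes is an $E$-complex.

For $D\le E$, we say that $C$ has \emph{$k$ free generators modulo $X^D$} if there are linear maps $i:\Lambda^k\to C$ and $p:C\to\Lambda^k$ with
\[ p\circ i=\id,\qquad \partial\circ i\equiv0,\qquad p\circ\partial\equiv0 \pmod{X^D}. \]
If $C$ and $C'$ have $k$ and $k'$ free generators modulo $X^D$, then $C\otimes C'$ has $kk'$.

\begin{lem}\label{lem:odd}
An $E$-complex of odd rank has a free generator modulo $X^{E/2}$.
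\end{lem}

\begin{proof}
We use induction on the rank. The claim is clear if $\partial\equiv0\bmod X^{E/2}$. Otherwise let $s<E/2$ be the least valuation of a matrix entry of $\partial$, and choose a basis vector $a$ with $\partial a=X^sb$ and $b\notin\mathfrak mC$. Then $\partial b\equiv0\bmod X^{E-s}$. If $b$ were a unit multiple of $a$ modulo $\mathfrak m$, then $\partial b$ would have valuation exactly $s<E-s$. So $a$ and $b$ extend to a basis $a,b,e_1,\dots,e_k$.

After adding a multiple of $a$ to each $e_i$, we may assume that $\partial e_i$ has no $b$-coordinate. The $b$-coordinate of $\partial^2e_i$ is then $X^s$ times the $a$-coordinate of $\partial e_i$, so the latter vanishes modulo $X^{E-s}$. Also, the block of $\partial$ on the $e_i$ squares to zero modulo $X^E$, because $\partial a$ has no $e_j$-coordinates and $\partial e_i$ has no $b$-coordinate. Thus, modulo $X^{E/2}$, the complex $C$ is the direct sum of the span of $a,b$ and an $E$-complex of odd rank $k$.
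\end{proof}

\begin{lem}\label{lem:det}
Suppose that $C$ has two free generators modulo $X^D$, and that $X^c\cdot\id_C$ is homotopic to a map which factors through a free module of rank one. Then $c\ge D$.
\end{lem}

\begin{proof}
Composing with $i$ and $p$ gives a $2\times2$ matrix over $\Lambda$ which has determinant zero and is congruent to $X^c\cdot\id$ modulo $X^D$. If $c<D$, any matrix with this congruence has a determinant of valuation $2c$.
\end{proof}

\subsection{The Orbifold $Y_K$}

Fix an odd integer $\nu\ge5$ and set
\[ \alpha=\frac1{2\nu}. \]
Let $r\in SO(3)$ be a rotation by $2\pi/\nu$, and let $\Gamma\subset SO(3)$ be a dihedral group of order $2\nu$ containing $r$. This group fixes no nonzero vector. Its centralizer in $SO(3)$ is trivial, since $\nu$ is odd.

The group $\Gamma$ acts on $S^3\subset\R^3\oplus\R$, and we put $Y_U=S^3/\Gamma$. The underlying space of $Y_U$ is a $3$-sphere. Its singular set is a planar theta graph with edges of orders $2$, $2$ and $\nu$. Choose a small ball which meets the edge of order $\nu$ in a trivial arc, and tie $K$ into this arc. The result is the orbifold $Y_K$. If $\pi_K$ is the knot group and $\mu$ is a meridian, then
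\[ \pi_1^{\mathrm{orb}}(Y_K)=\Gamma *_{r=\mu}\big(\pi_K/\langle\!\langle\mu^\nu\rangle\!\rangle\big). \]
There is a homomorphism $\Theta:\pi_1^{\mathrm{orb}}(Y_K)\to\Gamma$ which is the identity on $\Gamma$ and is abelian on $\pi_K$. It is injective on the isotropy groups, so $Y_K=\widetilde Y_K/\Gamma$ for a manifold $\widetilde Y_K$.

We call an orbifold $SO(3)$-bundle \emph{standard} if, at every point, the representation of the isotropy group on the fiber is isomorphic to its representation on the tangent space. In dimension four we use $\Lambda^+$ in place of the tangent space. Let $\B(Y_K)$ be the space of isomorphism classes of standard bundles with connection. The homomorphism $\Theta$ defines a flat connection, also written $\Theta$, and we let $\B_0(Y_K)$ be the component which contains it.

We identify $\mathfrak{so}(3)$ with $\mathfrak{su}(2)$ and put $\langle\xi,\xi'\rangle=-\tr(\xi\xi')$. The Chern--Simons functional is defined locally by
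\begin{equation}\label{eq:dCS}
d\CS_A(a)=\frac1{4\pi^2}\int\langle a\wedge F_A\rangle .
\end{equation}
Along a path of connections it drops by $\kappa=\frac1{8\pi^2}\int\tr(F\wedge F)$. In this normalization the basic instanton on $S^4$ has $\kappa=1$.

\begin{lem}\label{lem:orbifold}
\leavevmode
\begin{enumerate}
\item Every connection on a standard bundle over $Y_K$ has trivial stabilizer.
\item The flat connections in $\B(Y_K)$ correspond bijectively to the points of
\[ R(K)=\{\rho:\pi_K\to SU(2)\mid \rho(\mu)=\diag(e^{2\pi i\alpha},e^{-2\pi i\alpha})\}. \]
The group $H^1(Y_K;\operatorname{ad}\rho)$ is the space of $1$-cocycles on $\pi_K$ which vanish on $\mu$.
\item The functional $\CS$ descends to a map $\B_0(Y_K)\to\R/\alpha\Z$. We normalize it by $\CS(\Theta)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
An automorphism which preserves a connection is parallel, and at a vertex it commutes with $\Gamma$. This proves (1).

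The holonomy of a flat connection on a standard bundle has a unique conjugate which is the inclusion on $\Gamma$. Such a homomorphism is the same as a homomorphism $\pi_K\to SO(3)$ with $\mu\mapsto r$, and this has a unique lift in $R(K)$. Similarly, $H^0(\Gamma;\R^3)$ and $H^1(\Gamma;\R^3)$ vanish, so each class in $H^1$ has a unique representing cocycle which vanishes on $\Gamma$. This proves (2).

For (3), an automorphism of the bundle of $\Theta$ is a map $g:\widetilde Y_K\to SO(3)$ which is equivariant for conjugation by $\Gamma$. The obstruction to lifting $g$ to $SU(2)$ is an $r$-invariant class in $H^1(\widetilde Y_K;\F)$. Since $\nu$ is odd, the invariant classes form the group $H^1(\widetilde Y_K/\langle r\rangle;\F)$. The underlying space of $\widetilde Y_K/\langle r\rangle$ is the double cover of $S^3$ branched over the two edges of order $2$. These edges form an unknot, so the cover is $S^3$ and the obstruction vanishes. Hence $g$ changes $\CS$ by an integer on $\widetilde Y_K$, and by a multiple of $1/2\nu$ on $Y_K$.
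\end{proof}

\subsection{The Instanton Complex}

We use holonomy perturbations as in \cite[Section 3]{KM11}. A \emph{perturbation} is a function $f$ on $\B(Y_K)$ which is a convergent sum of terms
\[ \int_{D^2}h\big(\Hol_{\gamma_1(z)}(A),\dots,\Hol_{\gamma_k(z)}(A)\big)\,\eta(z). \]
Here the $\gamma_i(z)$ are families of loops which share a base point and miss the singular set, $h$ is smooth and invariant under conjugation, and $\eta$ is a compactly supported $2$-form with integral one. Perturbations form a Banach space whose norm controls the supremum of $f$ and of its gradient, and the word ``small'' refers to this norm. We write $\osc f=\sup f-\inf f$.

By a \emph{cobordism} we mean an oriented $4$-orbifold $W=\widetilde W/\Gamma$, where $\widetilde W$ is a manifold, which is locally isomorphic to $\R\times Y_U$ and has cylindrical ends on orbifolds of the form $Y_K$. Each component is required to have an end. A perturbation on $W$ consists of finitely many disjoint product regions $I\times Y_K$, which include the ends, with a path $f_t$ of perturbations on each. The path vanishes near the finite endpoints of $I$ and is eventually constant on each end. A \emph{solution} is a finite energy connection on a standard bundle which is anti-self-dual outside the product regions and satisfies $\dot A=-\grad(\CS+f_t)$ on them. The solutions on $\R\times Y_K$ with $f_t$ constant are the \emph{trajectories}.

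A solution has an analytic energy $e(A)\ge0$. It is the sum of $\frac1{8\pi^2}\int|F_A|^2$ outside the product regions and $\int\|\dot A\|^2dt$ on them, where the $L^2$ inner product is scaled by $1/4\pi^2$. It also has a topological energy $e_{\mathrm{top}}(A)$. This is $\kappa(A)$, plus the values of the perturbations at the incoming limits, minus their values at the outgoing limits. Differentiating $\CS+f_t$ along the product regions gives
\begin{equation}\label{eq:energy}
e(A)=e_{\mathrm{top}}(A)+\int(\partial_tf_t)(A(t))\,dt\le e_{\mathrm{top}}(A)+\int\sup(\partial_tf_t)\,dt .
\end{equation}
We call the last integral the \emph{size} of the perturbation on $W$. For a trajectory the two energies agree.

We rely on the following standard results about instanton moduli spaces, for which we refer to \cite{Don} and \cite[Section 3]{KM11}. As in \cite{CS,KM19}, they are applied on an orbifold by working with invariant connections in the charts. They hold when stabilizers are trivial, which is always the case here by Lemma \ref{lem:orbifold}.
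\begin{itemize}
\item \emph{Transversality.} For generic $f$, the critical points of $\CS+f$ are nondegenerate and finite in number, and the moduli spaces of trajectories are cut out transversely. We call such an $f$ \emph{regular}. A perturbation on a cobordism with regular limits, or a path of such perturbations, can be made regular by an arbitrarily small change on a compact part of the ends.
\item \emph{Compactness.} A sequence of solutions of bounded energy has a subsequence which converges to a broken solution, unless curvature concentrates at some point. In that case a rescaled subsequence converges to a non-flat instanton on $\R^4$.
\item \emph{Gluing.} Regular solutions can be glued uniquely along nondegenerate critical points. In particular, once-broken solutions account for the ends of one-dimensional moduli spaces without concentration, also when a neck is stretched.
\end{itemize}
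None of these results needs a relation between energy and index. Such a relation is normally used to control bubbling, and we use the next lemma in its place.

\begin{lem}\label{lem:bubble}
Curvature cannot concentrate in a sequence of solutions whose analytic energies are bounded by a number $E<\alpha$.
\end{lem}

\begin{proof}
The lifts of the solutions to $\widetilde W$ have analytic energy at most $2\nu E<1$. A bubble is a non-flat instanton on $\R^4$, so it has $\kappa\ge1$. The perturbation terms are uniformly bounded and disappear on rescaling, so a bubble would use up at least $\kappa$ of the analytic energy.
\end{proof}

Fix $E<\alpha$. For regular $f$, let $C(Y_K,f)$ be the free $\Lambda$-module on the critical points of $\CS+f$. We set
\[ \partial a=\sum_A X^{e(A)}\,b(A), \]
where $A$ runs over the trajectories from $a$ which have energy less than $E$ and are isolated modulo translation, and $b(A)$ is the other limit of $A$. The complex of a disjoint union is the tensor product of the complexes of its components.

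Now let $W$ be a cobordism with a regular perturbation of size at most $s$. We define a map $\Phi_{W,s}$ from the incoming complex to the outgoing one by counting the isolated solutions with $e_{\mathrm{top}}(A)+s<E$, each with weight $X^{e_{\mathrm{top}}(A)+s}$. By \eqref{eq:energy}, the exponent is at least $e(A)\ge0$.

\begin{prop}\label{prop:tqft}
\leavevmode
\begin{enumerate}
\item $C(Y_K,f)$ is an $E$-complex, and $\Phi_{W,s}$ is a chain map.
\item Suppose two choices of metric and perturbation on $W$ are joined by a path of choices which is constant far out on the ends and has size less than $s$ throughout. Then they give homotopic maps $\Phi_{W,s}$.
\item Suppose $W$ is obtained by gluing $W_1$ to $W_2$ along some of their ends, and the glued perturbation has size less than $s_1+s_2$. Then $\Phi_{W,s_1+s_2}$ is homotopic to the composite of $\Phi_{W_1,s_1}$ and $\Phi_{W_2,s_2}$ along those ends.
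\item The cylinder $\R\times Y_K$ with a constant perturbation gives the map $X^s\cdot\id$.
\end{enumerate}
\end{prop}

\begin{proof}
For (4), the isolated solutions are the constant ones. The other statements come from counting the ends of one-dimensional moduli spaces. These are taken over the given path in (2), and over the length of the neck in (3). The topological energy is locally constant and is additive under breaking, and every piece of a broken solution has a non-negative exponent. By \eqref{eq:energy}, the coefficient of $X^c$ in each identity only involves solutions of analytic energy at most $c$. For $c<E$, Lemma \ref{lem:bubble} shows that these moduli spaces have no ends other than the usual ones.
\end{proof}

\section{The Crossing Change Map}

In this section we realize crossing changes by perturbations on a fixed orbifold. The crossing change maps are then continuation maps.

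\begin{lem}\label{lem:cont}
Let $f_0$ and $f_1$ be regular perturbations on $Y_K$, and let $c>\osc(f_1-f_0)$. There are chain maps
\[ C(Y_K,f_0)\xrightarrow{\ F\ }C(Y_K,f_1)\xrightarrow{\ G\ }C(Y_K,f_0) \]
with $G\circ F\simeq X^c\cdot\id$.
\end{lem}

\begin{proof}
Write $c=s_0+s_1$ with $s_0>\sup(f_1-f_0)$ and $s_1>\sup(f_0-f_1)$. Monotone linear interpolations from $f_0$ to $f_1$ and back have sizes less than $s_0$ and $s_1$. After a small generic change they define $F$ and $G$. Up to that change, the glued perturbation is $f_0+\chi(t)(f_1-f_0)$, where $\chi$ rises from $0$ to $1$ and then falls back to $0$. Scaling $\chi$ down to zero gives a path of perturbations of size less than $c$. Now apply Proposition \ref{prop:tqft}.
\end{proof}

\begin{lem}\label{lem:cross}
Suppose that $K$ can be unknotted by $n$ crossing changes, and let $\epsilon>0$. There is a perturbation $f$ on $Y_K$ with
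\[ \osc f\le \frac{n}{\nu^2}+\epsilon \]
such that $\CS+f$ has exactly one critical point, and this critical point is nondegenerate.
\end{lem}

\begin{proof}
We may assume $n\ge1$. Choose crossing circles $c_1,\dots,c_n$ inside the ball in which $K$ is tied. They bound disjoint disks, each of which meets the edge of order $\nu$ in two points of opposite sign. Suitable $\pm1$ surgeries on the $c_i$ turn $Y_K$ into $Y_U$. Let $N_i=S^1\times D^2$ be a neighborhood of $c_i$, framed by its disk, with meridian $m_i$ and longitude $\ell_i$. The $i$th surgery imposes a relation $m_i=\ell_i^{\epsilon_i}$ with $\epsilon_i=\pm1$. Let $Y'$ be the complement of the interiors of the $N_i$.

If $\exp\xi$ is a rotation by $\phi<\pi$ and $\xi$ is its shortest logarithm, then $|\xi|^2/8\pi^2=(\phi/4\pi)^2$. Since $4\pi/\nu<\pi$, we can choose a smooth class function $h$ on $SO(3)$ such that $0\le h\le1/\nu^2+\epsilon/n$ and
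\[ h(\exp\xi)=\frac{|\xi|^2}{8\pi^2} \]
on a neighborhood of the set of rotations by angles at most $4\pi/\nu$. We define
\[ f(A)=\sum_{i=1}^n\pm\int_{D^2}h\big(\Hol_{S^1\times\{z\}\subset N_i}(A)\big)\,\eta(z), \]
with signs to be chosen. This has the required oscillation.

Let $A$ be a critical point of $\CS+f$. By \eqref{eq:dCS}, it is flat on $Y'$, and on $N_i$ it satisfies
\begin{equation}\label{eq:crit}
F_A=\pm\,\xi\,\eta,\qquad\text{where }\ \xi=4\pi^2\,\nabla h(\Hol).
\end{equation}
Here $\Hol$ is the holonomy around the $S^1$ factor, and $\nabla h$ is translated to the Lie algebra. The curvature vanishes when contracted with the $S^1$ direction, so $\Hol$ and $\xi$ are parallel sections over $N_i$.

The longitude $\ell_i$ bounds a disk in $Y'$ with two cone points. Its holonomy is therefore a product of two rotations by $2\pi/\nu$, and so it is a rotation by at most $4\pi/\nu$. By the choice of $h$, this means that $\xi$ is the shortest logarithm of $\Hol$. Integrating \eqref{eq:crit} over a meridian disk of $N_i$ gives $\Hol_{m_i}=\exp(\pm\xi)=\Hol_{\ell_i}^{\pm1}$. We choose the signs in $f$ so that the exponent is $\epsilon_i$.

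It follows that $A|_{Y'}$ extends to a flat connection on a standard bundle over the surgered orbifold $Y_U$. There is only one such connection, by Lemma \ref{lem:orbifold}. Its holonomy on the ball takes every oriented meridian of the edge to $r$, so it is trivial on each $\ell_i$. Thus $\xi=0$ and $A$ is flat. Since $\pi_1^{\mathrm{orb}}(Y')$ surjects onto $\pi_1^{\mathrm{orb}}(Y_K)$, the connection $A$ is determined by $A|_{Y'}$, and $A=\Theta$. Conversely, $\Theta$ is a critical point because its holonomy along each $c_i$ is trivial.

It remains to check nondegeneracy. Trivialize $\Theta$ over each $N_i$. A $1$-form $a$ in the kernel of the Hessian is closed on $Y'$, and on $N_i$ it satisfies the linearization of \eqref{eq:crit},
\[ da=\pm\Big(\oint_{S^1\times\{z\}}a\Big)\eta . \]
By Stokes' theorem the integral in parentheses is independent of $z$, and $\oint_{m_i}a=\epsilon_i\oint_{\ell_i}a$. So the class of $a|_{Y'}$ extends to a class in $H^1(Y_U;\operatorname{ad}\Theta)=0$, and $a|_{Y'}$ is exact. Then $\oint_{\ell_i}a=0$, so $a$ is closed on all of $Y_K$. The restriction map from $H^1(Y_K;\operatorname{ad}\Theta)$ to $H^1(Y';\operatorname{ad}\Theta)$ is injective, so $a$ is exact.
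\end{proof}

\begin{cor}\label{cor:factor}
Let $K$ be any knot.
\begin{enumerate}
\item The complex $C(Y_K,f)$ has odd rank for every regular $f$.
\item If $c>u(K)/\nu^2$ and $f$ is regular and sufficiently small, then $X^c\cdot\id$ factors up to homotopy through a complex of rank one.
\end{enumerate}
\end{cor}

\begin{proof}
Take the perturbation of Lemma \ref{lem:cross} with $n=u(K)$ and $\epsilon$ small, and change it slightly to a regular perturbation $f_1$. It still has a single critical point. Statement (2) now follows from Lemma \ref{lem:cont}. For (1), join $f$ to $f_1$ by a generic path. Since there are no reducible connections, the critical points over this path form a compact $1$-manifold, as in \cite{Tau}. Its boundary has an even number of points.
\end{proof}

\section{The Connected Sum Map}

The orbifold $Y_{K\#J}$ is the connected sum of $Y_K$ and $Y_J$ at a vertex of each theta graph. In this section we use this description to compare the three complexes.

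\begin{lem}\label{lem:sum}
Let $\epsilon>0$. For all sufficiently small regular perturbations $f_K$, $f_J$ and $f$, there are chain maps
\[ C(Y_K,f_K)\otimes C(Y_J,f_J)\xrightarrow{\ M\ }C(Y_{K\#J},f)\xrightarrow{\ M'\ }C(Y_K,f_K)\otimes C(Y_J,f_J) \]
with $M'\circ M\simeq X^\epsilon\cdot\id$.
\end{lem}

\begin{proof}
Let $W$ be the cobordism from $Y_K\sqcup Y_J$ to $Y_{K\#J}$ obtained by attaching an orbifold $1$-handle $I\times B^3/\Gamma$ at the two vertices. Let $W'$ be the reverse cobordism. On each cobordism below, we switch off the perturbations of the ends in a collar and add a much smaller generic term. These perturbations, and the paths which join them, have size bounded by a fixed multiple of the norms of $f_K$, $f_J$ and $f$. So we may assume that all sizes are less than $\epsilon/2$.

Put $M=\Phi_{W,\epsilon/2}$ and $M'=\Phi_{W',\epsilon/2}$. By Proposition \ref{prop:tqft}, we have $M'\circ M\simeq\Phi_{Z,\epsilon}$, where $Z=W\cup W'$.

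The cocore of the handle in $W$ and its mirror image in $W'$ form a copy of $S^3/\Gamma=Y_U$ in $Z$. It separates $Z$ into two pieces $Z_K$ and $Z_J$. The piece $Z_K$ is the cylinder on $Y_K$ with a ball $B^4/\Gamma$ removed, and similarly for $Z_J$. The unperturbed functional on $Y_U$ has the single nondegenerate critical point $\Theta$. Its trajectories have energy in $\alpha\Z$, so the only one below $E$ is constant. Hence we can use the zero perturbation on $Y_U$, and $C(Y_U,0)=\Lambda$. Stretching the neck along $Y_U$ gives
\[ \Phi_{Z,\epsilon}\simeq\Phi_{Z_K,\epsilon/2}\otimes\Phi_{Z_J,\epsilon/2}. \]

Now consider $B^4/\Gamma$ with a cylindrical end and no perturbation. A solution of energy less than $\alpha$ lifts to an instanton on $\R^4$ with $\kappa<1$, so it is flat. There is exactly one flat connection on a standard bundle. It is isolated and regular, because its lift is trivial and $b_1=b^+=0$ for the ball. So $\Phi_{B^4/\Gamma,0}=1$. Gluing this ball to $Z_K$ gives back the cylinder on $Y_K$, and Proposition \ref{prop:tqft} shows that $\Phi_{Z_K,\epsilon/2}\simeq X^{\epsilon/2}\cdot\id$. The same holds for $Z_J$.
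\end{proof}

\section{Unknotting Number Bounds and Algebraic Knots}

Consider the numbers $0<D<\alpha/2$ with the following property: for some metric on $Y_K$, there are arbitrarily small regular perturbations $f$ such that $C(Y_K,f)$ has two free generators modulo $X^D$. This does not depend on the choice of $E\in[D,\alpha)$. We define
\[ \uu_\nu(K)=\nu^2\sup D, \]
and set $\uu_\nu(K)=0$ if there is no such $D$. The complex of the unknot has one generator, so $\uu_\nu(K)$ measures how high a power of $X$ is needed to kill the extra generators of $K$.

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Suppose that $D$ has the property above and that $u(K\#J)/\nu^2<D$. Set $E=2D<\alpha$, and choose $c$ and $\epsilon>0$ with
\[ u(K\#J)/\nu^2<c<c+\epsilon<D. \]
Choose small regular perturbations so that $C(Y_K,f_K)$ has two free generators modulo $X^D$. By Corollary \ref{cor:factor}(1) and Lemma \ref{lem:odd}, the complex $C(Y_J,f_J)$ has one free generator modulo $X^D$. So the tensor product $C$ of these complexes has two.

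By Lemma \ref{lem:sum}, the map $X^{c+\epsilon}\cdot\id_C$ is homotopic to $M'\circ(X^c\cdot\id)\circ M$. By Corollary \ref{cor:factor}(2) applied to $K\#J$, this factors up to homotopy through a complex of rank one. Lemma \ref{lem:det} gives $c+\epsilon\ge D$, a contradiction.
\end{proof}

\subsection{A Lower Bound from Flat Connections}

To estimate $\uu_\nu(K)$ it is enough to know the flat connections.

\begin{lem}\label{lem:circle}
Suppose that $R(K)\subset\B_0(Y_K)$, and that $R(K)$ contains a circle $S$ along which $H^1(Y_K;\operatorname{ad}\rho)$ is one-dimensional. Let $0<\delta\le\alpha/2$, and suppose that $\CS(S)$ is at distance at least $\delta$ in $\R/\alpha\Z$ from $\CS(\rho)$ for every $\rho\in R(K)\setminus S$. Then $\uu_\nu(K)\ge\nu^2\delta$.
\end{lem}

\begin{proof}
Fix $D<\delta$. The circle $S$ is a Morse--Bott critical manifold of $\CS$. Take a perturbation which restricts to a Morse function on $S$ with two critical points, scale it down, and make it regular by a much smaller change. Call the result $f$. By the implicit function theorem, $\CS+f$ has exactly two critical points $a$ and $b$ near $S$. By compactness, all the others are near $R(K)\setminus S$.

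The energy of a trajectory is congruent modulo $\alpha$ to the difference of the values of $\CS+f$ at its limits. So for small $f$, no trajectory of energy less than $D$ joins $a$ or $b$ to any other critical point, or joins either point to itself nontrivially. The trajectories of energy less than $D$ between $a$ and $b$ all run in the same direction and have the same small energy. Let $C_S$ be the complex over $\F$ with basis $a,b$ whose differential counts them. If this differential is zero, then $a$ and $b$ are two free generators modulo $X^D$, and the lemma follows.

The vanishing of this differential is a case of the standard fact that a Morse--Bott critical manifold contributes its own homology to the Floer complex \cite{AB,Fuk}. We recall the argument. It uses solutions which converge exponentially to points of $S$, and all solutions below have energy less than $D$. Fix a point $\rho\in S$. Counting isolated solutions from $\rho$ to $a$ or $b$, for a path of perturbations from $0$ to $f$, gives an element $v\in C_S$. Counting isolated solutions from $a$ or $b$ to any point of $S$, for a path from $f$ to $0$, gives a map $w:C_S\to\F$. An unperturbed trajectory with one limit on $S$ is constant or has energy at least $\delta$, so no breaking occurs on the unperturbed ends. Hence $v$ is a cycle and $w$ is a cocycle.

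Now switch on $f$ for a length of time $L\in[0,\infty)$, and consider the solutions from $\rho$ to $S$. At $L=0$ there is only the constant solution, and it is regular by the Morse--Bott condition. The ends with $L\to\infty$ are counted by $w(v)$. So $w(v)=1$ and $H_*(C_S)\ne0$. Since $C_S$ is two-dimensional, its differential is zero.
\end{proof}

\subsection{Flat Connections for Algebraic Knots}

We say that an element of $SU(2)$ has \emph{angle} $\theta\in[0,1/2]$ if its eigenvalues are $e^{\pm2\pi i\theta}$. The angle of a product is at most the sum of the angles. The \emph{meridional angle} of a representation $\rho$ of a knot group is the angle of $\rho(\mu)$. The following description for torus knots is due to Klassen \cite{Kla}.

\begin{lem}\label{lem:torus}
Let $2\le p<q$ be coprime and put $N=pq$. The conjugacy classes of irreducible $SU(2)$ representations of $\pi_{T_{p,q}}$ form open arcs, each parametrized by the meridional angle.
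\begin{enumerate}
\item The endpoints of the arcs are the abelian representations of meridional angle $j/2N$, where $0<j<N$ and $j$ is divisible by neither $p$ nor $q$. Each of these is an endpoint of exactly one arc.
\item On the arc with endpoint $j/2N$, the longitude satisfies $\rho(\lambda)=(-1)^j\rho(\mu)^{-N}$. The two endpoints of an arc have $j$ of the same parity.
\item At an irreducible $\rho$, the cocycles which vanish on $\mu$ form a one-dimensional space.
\end{enumerate}
\end{lem}

\begin{proof}
Write the group as $\langle x,y\mid x^p=y^q\rangle$, and let $z=x^p$ be the central element. Then $\mu=x^ky^l$ with $kq+lp=1$, and $\lambda=z\mu^{-N}$. If $\rho$ is irreducible, then $\rho(z)=\pm1$, while $\rho(x)$ and $\rho(y)$ are not central. Since $k$ is prime to $p$ and $l$ is prime to $q$, the elements $\rho(x^k)$ and $\rho(y^l)$ are not central either.

Fix the conjugacy classes of $\rho(x)$ and $\rho(y)$. The representations with these classes form $S^2\times S^2$. Up to conjugacy they are parametrized by the angle $\phi\in[0,\pi]$ between the two axes, and
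\[ \tr\rho(\mu)=c_1+c_2\cos\phi\qquad\text{with }c_2\ne0. \]
So the irreducible ones form an arc on which the meridional angle is strictly monotone. At the endpoints $\rho$ is abelian, so $\rho(x)=\rho(\mu)^q$, $\rho(y)=\rho(\mu)^p$ and $\rho(z)=\rho(\mu)^N$. This gives the listed angles, with $\rho(z)=(-1)^j$. Conversely, each listed angle determines the two conjugacy classes. This proves (1) and (2).

For (3), the value of a cocycle on $z$ is an invariant vector, hence zero. So the cocycles are those of $\Z/p*\Z/q$, and they form the tangent space to $S^2\times S^2$. The map $\rho\mapsto\rho(\mu)$ from $S^2\times S^2$ to $SU(2)$ is a submersion at $\rho$. Indeed, conjugation accounts for the directions along the conjugacy class, and the trace has nonzero derivative in $\phi$. The kernel of the derivative therefore has dimension one.
\end{proof}

A nontrivial algebraic knot $K$ is either a torus knot $T_{p,q}$ with $2\le p<q$, or the $(p,q)$-cable of a nontrivial algebraic knot $K'$, where $p\ge2$ and
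\begin{equation}\label{eq:alg}
q>pN'.
\end{equation}
Here $N'=p'q'$ is the product of the last pair of parameters of $K'$ \cite{EN}. In both cases we call $(p,q)$ the \emph{last pair} of $K$ and write $N=pq$. In the second case, abelianizing $\pi_{K'}$ gives a surjection $\pi_K\to\pi_{T_{p,q}}$ which preserves the meridian and the longitude.

\begin{lem}\label{lem:cable}
Let $K$ be an algebraic knot which is a cable of $K'$ as above. Every $SU(2)$ representation $\rho$ of $\pi_K$ with meridional angle less than $1/(2pN')$ factors through $\pi_{T_{p,q}}$. So does every cocycle with coefficients in $\operatorname{ad}\rho$.
\end{lem}

\begin{proof}
We prove this by induction on the number of cablings, together with the following statement about an algebraic knot $K$.
\begin{itemize}
\item[$(*)$] If $0\le\theta<1/2N$, then all representations of meridional angle $\theta$ are abelian, and $\Delta_K(e^{4\pi i\theta})\ne0$.
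\end{itemize}
For torus knots, $(*)$ follows from Lemma \ref{lem:torus} and the fact that the roots of $\Delta_{T_{p,q}}$ are $N$th roots of unity other than $1$.

Assume $(*)$ for $K'$, and let $\rho$ be as in the lemma. The meridian of $K'$ is a product of $p$ meridians of $K$, so its angle $\theta'$ is less than $1/2N'$. Hence $\rho$ is abelian on $\pi_{K'}$, and it factors through $\pi_{T_{p,q}}$.

Over $\pi_{K'}$ we have $\operatorname{ad}\rho=\R\oplus\mathbb C$, where the meridian acts on $\mathbb C$ by $t=e^{4\pi i\theta'}$. A cocycle with values in a trivial summand is a homomorphism. If $t\ne1$, a cocycle with values in $\mathbb C$ is a coboundary, because $\Delta_{K'}(t)\ne0$. In either case the cocycle vanishes on the commutator subgroup of $\pi_{K'}$, which acts trivially. So it descends to $\pi_{T_{p,q}}$.

Finally, $1/2N<1/(2pN')$ by \eqref{eq:alg}, and $\Delta_K(t)=\Delta_{K'}(t^p)\Delta_{T_{p,q}}(t)$. So $(*)$ holds for $K$.
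\end{proof}

\begin{prop}\label{prop:estimate}
Let $K$ be an algebraic knot with last pair $(p,q)$, and let $\nu\ge5$ be odd with $N/3<\nu<N$. If $K$ is not a torus knot, assume also that $\nu\ge q$. Put
\[ s_j=\frac{(N-j\nu)^2}{4N}, \]
and let $s=s_2$ if $p\ge3$ and $2\nu<N$, and $s=0$ otherwise. Then
\[ \uu_\nu(K)\ge\min\Big\{s_1-s,\ \frac\nu2-s_1\Big\}. \]
\end{prop}

\begin{proof}
If $K$ is not a torus knot, then $\nu\ge q>pN'$, so $\alpha<1/(2pN')$. By Lemma \ref{lem:cable}, the set $R(K)$ and its cohomology groups are then the same as for $T_{p,q}$. So we can read them off from Lemma \ref{lem:torus}.

Put $\alpha_j=j/2N$. We have $\alpha_1<\alpha<\alpha_3$. The arc with endpoint $\alpha_1$ has its other endpoint at $\alpha_3$ or beyond, so it crosses the angle $\alpha$. The only other arc which can do so starts at $\alpha_2$, and this happens exactly when $p\ge3$ and $2\nu<N$. An irreducible conjugacy class gives a circle in $R(K)$. Therefore $R(K)$ consists of $\Theta$, a circle $S_1$, and, if $p\ge3$ and $2\nu<N$, a second circle $S_2$. The group $H^1$ is one-dimensional along $S_1$.

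We compute $\CS(S_j)$ by the method of Kirk and Klassen \cite{KK}. Let $m$ be a small meridian of the edge of order $\nu$ in $Y_U$, bounding a disk $D_0$. We obtain $Y_K$ by removing a neighborhood of $m$, attaching a collar $T^2\times[0,1]$, and then attaching the exterior of $K$. Here $\mu$ is glued to the longitude of $m$, and $\lambda$ to the meridian of $m$. Use coordinates $x,y\in\R/\Z$ on $T^2$ along $\mu$ and $\lambda$, and write $\sigma=\diag(2\pi i,-2\pi i)$.

Near $D_0$ the holonomy of $\Theta$ preserves an axis, so $\sigma$ defines a parallel section of the adjoint bundle there. If $\omega$ is a closed $1$-form dual to $D_0$, then $\Theta+\beta\sigma\omega$ is a flat connection on the complement of $m$ for every $\beta\in\R$. On the boundary torus it is gauge equivalent to $\sigma(\alpha\,dx+\beta\,dy)$.

On the exterior of $K$, choose a piecewise smooth path of flat connections with boundary values $\sigma(\theta(t)\,dx+\beta(t)\,dy)$ as follows. The first part of the path is abelian, with $\beta=0$ and $\theta$ decreasing from $\alpha$ to $\alpha_j$. The second part follows the irreducible arc while $\theta$ increases from $\alpha_j$ back to $\alpha$. On this part $\beta=-N(\theta-\alpha_j)$, by Lemma \ref{lem:torus}(2).

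Extend these connections by $\Theta+\beta(t)\sigma\omega$ over the complement of $m$. On the collar, interpolate the coefficient of $dx$ from $\alpha$ to $\theta(t)$. This gives a path in $\B(Y_K)$ from $\Theta$ to a point of $S_j$, so $R(K)\subset\B_0(Y_K)$. The curvature is supported on the collar, and $|\sigma|^2=8\pi^2$, so \eqref{eq:dCS} gives
\[ \frac{d}{dt}\CS=\pm2\,(\alpha-\theta(t))\,\dot\beta(t). \]
The sign depends only on orientations and is the same for both values of $j$. Integrating, we get
\[ \CS(S_j)=\mp2\int_{\alpha_j}^{\alpha}N(\alpha-\theta)\,d\theta=\mp N(\alpha-\alpha_j)^2=\mp\frac{s_j}{\nu^2}. \]

After multiplication by $\nu^2$, the period $\alpha$ becomes $\nu/2$. Up to a common sign, the value on $S_1$ becomes $s_1$, and the other values become $0$ and $s$. The inequalities $N/3<\nu<N$ imply $0\le s<s_1<\nu/2$. So the distance in $\R/\frac\nu2\Z$ from $s_1$ to $\{0,s\}$ is at least $\min\{s_1-s,\nu/2-s_1\}$. This minimum is at most $\nu/4=\nu^2\alpha/2$, and Lemma \ref{lem:circle} applies.
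\end{proof}

\subsection{The Unknotting Bounds}

It remains to choose $\nu$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $J$ is arbitrary, taking mirrors reduces us to the case where $K$ is a nontrivial algebraic knot. Let $(p,q)$ be its last pair and write $\nu=tN$. Then
\[ \frac{s_1}{N}=\frac{(1-t)^2}{4},\qquad \frac{s_1-s_2}{N}=\frac{t(2-3t)}{4},\qquad \frac{\nu/2-s_1}{N}=\frac t2-\frac{(1-t)^2}{4}. \]
For $0.35\le t\le0.5$, all three quantities are at least $1/16$.

We first show that $u(K\#J)\ge N/16$. If $N\le16$, this holds because $K\#J$ is nontrivial. If $N\ge17$, the interval $[0.35N,\,0.5N]$ has length greater than $2$, so it contains an odd integer $\nu\ge5$. If $p\ge3$, any such $\nu$ exceeds $q$. If $p=2$, we choose $\nu=q=N/2$. In both cases Proposition \ref{prop:estimate} applies, and Theorem \ref{thm:bound} gives the claim.

Next, an algebraic knot has $u(K)=g(K)$ by \cite{KM93}, and $2g(K)<N$. The inequality is clear for torus knots. For cables it follows by induction from \eqref{eq:alg}:
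\[ 2g(K)=2p\,g(K')+(p-1)(q-1)<q+(p-1)(q-1)<N. \]
Therefore $u(K\#J)\ge N/16\ge u(K)/8$.

Finally, let $K=T_{2,n}$, so that $N=2n$ and $s=0$. For $0.37\le t\le0.42$, both $s_1$ and $\nu/2-s_1$ are at least $N/12=n/6$. If $n\ge21$, there is an odd $\nu$ in this range. For $n\le5$ the bound is trivial. For the remaining $n$, the following table gives a value of $\nu$ and the resulting bound $\lceil\min\{s_1,\nu/2-s_1\}\rceil$, which is at least $n/6$ in each case.
\[
\begin{array}{c|ccccccc}
n&7&9&11&13&15&17&19\\ \hline
\nu&5&7&9&11&11&13&15\\
\text{bound}&2&2&2&3&3&4&4
\end{array}
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ribbon}]
The upper bound comes from unknotting the two summands separately. The lower bounds follow from Theorem \ref{thm:main}, applied in the second statement to the summand with the larger unknotting number.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:twist}]
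In the solid torus which is the exterior of the twisting circle, $K_0$ is homotopic to the standard $(\ell,1)$ curve. So the two differ by some number $d_0$ of crossing changes inside this solid torus. These crossing changes commute with twisting. Hence, with a suitable sign convention for $m$, the knot $K_m$ differs from $T_{\ell,\ell m+1}$ by at most $d_0$ crossing changes. Theorem \ref{thm:main} gives
\[ u(K_m\#J)\ge\frac{\ell\,|\ell m+1|}{16}-d_0 \]
whenever this torus knot is nontrivial. There are at most two other values of $m$, and we absorb them into the constant $d$.
\end{proof}

\begin{thebibliography}{KM19}

\bibitem[AB96]{AB} D. Austin and P. Braam, \emph{Equivariant Floer theory and gluing Donaldson polynomials}, Topology 35 (1996), 167--200.

\bibitem[AD19]{AD} A. Alishahi and N. Dowlin, \emph{The Lee spectral sequence, unknotting number, and the knight move conjecture}, Topology Appl. 254 (2019), 29--38.

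\bibitem[AE20]{AE} A. Alishahi and E. Eftekhary, \emph{Knot Floer homology and the unknotting number}, Geom. Topol. 24 (2020), 2435--2469.

\bibitem[Ali19]{Ali} A. Alishahi, \emph{Unknotting number and Khovanov homology}, Pacific J. Math. 301 (2019), 15--29.

\bibitem[BD95]{BD} P. Braam and S. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer Memorial Volume, Birkh\"auser, 1995, 195--256.

\bibitem[BH25]{BH1} M. Brittenham and S. Hermiller, \emph{Unknotting number is not additive under connected sum}, arXiv:2506.24088.

\bibitem[BH26]{BH2} M. Brittenham and S. Hermiller, \emph{Unknotting number and connected sums: the knots $4_1$ and $5_1$}, arXiv:2601.18757.

\bibitem[Che98]{Che} Yu. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998), 213--226.

\bibitem[CS99]{CS} O. Collin and B. Steer, \emph{Instanton Floer homology for knots via $3$-orbifolds}, J. Differential Geom. 51 (1999), 149--202.

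\bibitem[DKT26]{DKT} A. Dranowski, Y. Kabkov and D. Tubbenhauer, \emph{Unknotting number is strictly subadditive for the trefoil}, arXiv:2611.29233.

\bibitem[Don02]{Don} S. Donaldson, \emph{Floer Homology Groups in Yang--Mills Theory}, Cambridge University Press, 2002.

\bibitem[DS24]{DS} A. Daemi and C. Scaduto, \emph{Chern--Simons functional, singular instantons, and the 4-dimensional clasp number}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Ech19]{Ech} M. Echeverria, \emph{A generalization of the Tristram--Levine knot signatures as a singular Furuta--Ohta invariant for tori}, preprint, 2019.

\bibitem[EN85]{EN} D. Eisenbud and W. Neumann, \emph{Three-Dimensional Link Theory and Invariants of Plane Curve Singularities}, Princeton University Press, 1985.

\bibitem[Fuk96]{Fuk} K. Fukaya, \emph{Floer homology of connected sum of homology $3$-spheres}, Topology 35 (1996), 89--136.

\bibitem[Imo24]{Imo} H. Imori, \emph{Instanton knot invariants with rational holonomy parameters and an application for torus knot groups}, Algebr. Geom. Topol. 24 (2024).

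\bibitem[JMZ20]{JMZ} A. Juh\'asz, M. Miller and I. Zemke, \emph{Knot cobordisms, bridge index, and torsion in Floer homology}, J. Topol. 13 (2020), 1701--1724.

\bibitem[KK90]{KK} P. Kirk and E. Klassen, \emph{Chern--Simons invariants of $3$-manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990), 343--367.

\bibitem[Kla91]{Kla} E. Klassen, \emph{Representations of knot groups in $SU(2)$}, Trans. Amer. Math. Soc. 326 (1991), 795--828.

\bibitem[KM93]{KM93} P. Kronheimer and T. Mrowka, \emph{Gauge theory for embedded surfaces, I}, Topology 32 (1993), 773--826.

\bibitem[KM04]{KM04} P. Kronheimer and T. Mrowka, \emph{Dehn surgery, the fundamental group and $SU(2)$}, Math. Res. Lett. 11 (2004), 741--754.

\bibitem[KM11]{KM11} P. Kronheimer and T. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011), 835--918.

\bibitem[KM19]{KM19} P. Kronheimer and T. Mrowka, \emph{Tait colorings, and an instanton homology for webs and foams}, J. Eur. Math. Soc. 21 (2019), 55--119.

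\bibitem[Sch85]{Sch} M. Scharlemann, \emph{Unknotting number one knots are prime}, Invent. Math. 82 (1985), 37--55.

\bibitem[Tau90]{Tau} C. Taubes, \emph{Casson's invariant and gauge theory}, J. Differential Geom. 31 (1990), 547--599.

\bibitem[Ush13]{Ush} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 57--128.

\bibitem[Wen37]{Wendt} H. Wendt, \emph{Die gordische Aufl\"osung von Knoten}, Math. Z. 42 (1937), 680--696.

\end{thebibliography}

\end{document}
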